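\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\begin{document}
\title{On the real and complex cohomology algebras of the bimeromorphic models of a K\"ahler manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
A compact K\"ahler manifold of dimension at most $3$ has arbitrarily small deformations which are
projective, by the work of Kodaira \cite{kodaira} and Lin \cite{lin}. From dimension $4$ on, there
are obstructions of a topological nature:

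\begin{theo} (Voisin \cite{voisin1}) For each $n\geq4$, some compact K\"ahler manifold of dimension
$n$ is not homotopy equivalent to any projective manifold.
\end{theo}

This result has been strengthened in two ways. The first is due to Deligne (see \cite{voisin1},
3.1), who gave examples where the obstruction can be read on the cohomology algebra with
{\it complex} coefficients. His examples are blow-ups of tori, so they have bimeromorphic models
which deform to projective manifolds. The second is the negative solution of the birational Kodaira
problem:

\begin{theo}\label{old} (Voisin \cite{voisin2}) For each even $n\geq10$, there is a compact K\"ahler
manifold of dimension $n$, none of whose smooth compact bimeromorphic models has the rational
cohomology algebra of a projective manifold.
\end{theo}
(The preprint version announces $n\geq8$, but the construction begins in dimension $10$.) These
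manifolds, which are studied further in \cite{GS}, are uniruled. By a recent theorem of Hacon and
Wang \cite{HW}, compact K\"ahler manifolds of non-negative Kodaira dimension do have algebraic
approximations up to bimeromorphic equivalence.

The obstruction in Theorem \ref{old} is arithmetic, and an isomorphism of real or complex cohomology
algebras need not respect the rational structures. Deligne recovers the rational subspaces he needs
by blowing up four subtori a different number of times. This device is not available when the model
is arbitrary, and one is led to the following:

\vspace{0.3cm}

{\bf Question.} {\it Does every compact K\"ahler manifold have a smooth bimeromorphic model with the
real, or at least the complex, cohomology algebra of a projective manifold?}

\vspace{0.3cm}

We prove that the answer is negative in all dimensions starting from $5$.

\begin{theo}\label{main}
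a) For each $n\geq5$, there is a compact K\"ahler manifold $X$ of dimension $n$ such that no compact
complex manifold bimeromorphic to $X$ has the complex cohomology algebra of a projective manifold.
If $n\geq6$, one can choose $X$ simply connected.

b) There is a simply connected compact K\"ahler manifold $X$ of dimension $5$ such that no compact
complex manifold bimeromorphic to $X$ has the real cohomology algebra of a projective manifold.
\end{theo}

Thus in every dimension $\geq5$ there is a bimeromorphic class of simply connected K\"ahler manifolds
which contains no projective real homotopy type. As in Theorem \ref{old}, the models are not assumed
to be K\"ahler. Part a) implies the same statement over any field of characteristic $0$, for example
$\Q_\ell$. Two cases are not settled here: dimension $4$, and complex coefficients for simply
connected fivefolds.

We take from \cite{voisin1} the tori on which the construction is based. We take from \cite{voisin2}
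the idea of working with a bundle over a torus quotient with few subvarieties, and of recovering a
second Chern class from products of divisor classes. (Projective bundles over tori were proposed as a
test for the Kodaira problem in \cite{DEP}.) In place of Poincar\'e bundles we use a single rank $2$
sheaf given by the Serre construction, which lowers the dimension. To change the coefficients, we
study the automorphism group of the cohomology algebra of an arbitrary model. The main point is that
the normalizer of a maximal torus in this group cannot permute the three embeddings of a certain
cubic field. This field therefore survives in every rational form of the algebra.

\section{Construction of the examples\label{sec1}}
The {\it Hodge group} of a rational Hodge structure is the smallest algebraic group defined over $\Q$
through which factors the cocharacter acting by $z^{p-q}$ on $H^{p,q}$. It is connected. For a
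polarizable Hodge structure, it is reductive and has a maximal torus defined over $\Q$ which is
{\it compact}, meaning that complex conjugation acts by $-1$ on its characters (see \cite{mumford},
\S3). Its quotient tori are then compact as well.

Let $T$ be a complex torus of dimension $2$ with an endomorphism $\phi$, and let $V=H^1(T,\Q)$. We
assume:

\vspace{0.3cm}

(*) {\it The eigenvalues $\lambda_1,\ldots,\lambda_4$ of $\phi$ on $V$ are distinct and not real, and
$Aut\,\C$ permutes them through the full symmetric group $\mathfrak{S}_4$.}

\vspace{0.3cm}

Such tori are constructed in \cite{voisin1}, section 1; one can start from the polynomial $x^4+x+1$.
We choose eigenvectors $\epsilon_i$, numbered so that $V^{1,0}=\langle\epsilon_1,\epsilon_2\rangle$
and complex conjugation acts as the permutation $(13)(24)$. The diagonal matrices in this basis form
a torus $\TT_V\subset SL(V)$ defined over $\Q$, with character group
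$$\Lambda=(\mathbb{Z}e_1\oplus\cdots\oplus\mathbb{Z}e_4)/\mathbb{Z}(e_1+\cdots+e_4).$$
By (*), $\TT_V$ has no non-trivial proper subtorus defined over $\Q$, so it is the Hodge group of $V$.
It is not compact. Hence $T$ is simple and not projective.

Let $q(\alpha)=\int_T\alpha^2$ be the intersection form on $\bigwedge^2V$. The space
$\bigwedge^2V_\C$ is the sum of the six lines $L_{ij}=\C\,\epsilon_i\wedge\epsilon_j$, and is the
orthogonal sum of the three planes
$$\Pi_1=L_{12}\oplus L_{34},\quad\Pi_2=L_{13}\oplus L_{24},\quad\Pi_3=L_{14}\oplus L_{23}.$$
By (*), the rational endomorphisms of $\bigwedge^2V$ preserving each $L_{ij}$ form a field $K$ of
degree $6$ with no quadratic subfield. We write $t^*$ for the adjoint of $t$ with respect to $q$. The
self-adjoint elements of $K$ form a cubic field $K_0$, which acts on $\Pi_i$ through a real embedding
$\tau_i$. The three fields $\tau_i(K_0)$ are distinct.

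\begin{lemm}\label{planes} Let $g$ be a similitude of $(\bigwedge^2V_\C,q)$. Assume that
$gtg^{-1}\in\C t'$ for some $t,t'\in K$ with $t\notin\Q$. Then $g(\Pi_i)=\Pi_i$ for each $i$.
\end{lemm}
{\bf Proof.} Since $t$ has degree $>2$ over $\Q$, one of $t+t^*$, $tt^*$ is an irrational element $b$
of $K_0$. Conjugation by $g$ commutes with adjunction, so $gbg^{-1}=\lambda b'$ with $b'\in K_0$,
$\lambda\in\C$. From $\lambda^2\,Tr\,b'^2=Tr\,b^2>0$ we get $\lambda^2\in\Q$, so that
$b''=gb^2g^{-1}$ belongs to $K_0$. Now $b''$ acts on $g(\Pi_i)$ by $\tau_i(b^2)$. This number
generates the cubic field $\tau_i(K_0)$, hence differs from $\tau_j(b'')$ for $j\not=i$. \cqfd

We now define a torus $\Theta\cong T^2$, an abelian variety $C$ of dimension $n-5$, a finite group
$\Gamma$ acting on both, and a $\Gamma$-stable set $\mathcal{H}$ of surjective homomorphisms
$\Theta\rightarrow T$. There are two cases.

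\vspace{0.3cm}

{\bf Case I} ($n\geq5$). We take $\Theta=\{(z_1,z_2,z_3)\in T^3,\ \sum z_i=0\}$, with the permutation
action of $\Gamma=\mathfrak{S}_3$, and $\mathcal{H}=\{z_i+\phi z_j,\ i\not=j\}$. We take
$C=C_1^{n-5}$, where $C_1$ is an elliptic curve without complex multiplication, and $\Gamma$ acts on
$C$ by $\pm Id$ through the sign character.

{\bf Case II} ($n=5$). We take $\Theta=T\times T$, the group $\Gamma$ generated by
$(z_1,z_2)\mapsto(z_1,-z_2)$, and $\mathcal{H}=\{z_1\pm z_2,\ z_1\pm\phi z_2\}$. Here $C$ is a point.

\vspace{0.3cm}

Put $B=\Theta/\Gamma$. In Case I this is the singular model of the generalized Kummer fourfold of
\cite{beauville}. Fix two distinct points $o_1,o_2\in T$, and let
$$Z=\bigcup_{p\in\mathcal{H}}p^{-1}\{o_1,o_2\}\subset\Theta.$$
As $\phi$ has degree $4$ over $\Q$, no two elements of $\mathcal{H}$ are proportional over the field
$\Q[\phi]$. So the components of the surface $Z$ meet only in a finite set $Sing\,Z$.

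The Serre construction gives a locally free extension
$$0\rightarrow\OO_T\rightarrow E_0\rightarrow\mathcal{I}_{\{o_1,o_2\}}\rightarrow0.$$
Indeed, the obstruction map
$\C^2=H^0(\mathcal{E}xt^1(\mathcal{I}_{\{o_1,o_2\}},\OO_T))\rightarrow H^2(\OO_T)$ is dual to the
evaluation of $2$-forms at the two points, so its kernel contains a vector with both coordinates
non-zero. Take the fibered product over $\OO_\Theta$ of the bundles $p^*E_0$, $p\in\mathcal{H}$, and
divide it by the kernel of the sum map $\OO_\Theta^{\mathcal{H}}\rightarrow\OO_\Theta$. We get a
$\Gamma$-equivariant extension
$$0\rightarrow\OO_\Theta\rightarrow E\rightarrow\mathcal{I}_Z\rightarrow0.$$
Away from $Sing\,Z$, it is locally isomorphic to one of the extensions $p^*E_0$. There $E$ is thus a
vector bundle, with $c_1(E)=0$ and $c_2(E)=[Z]$.

Principalizing the Fitting ideal of $E$, we find an equivariant sequence of blow-ups with smooth
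centers $\widetilde\Theta\rightarrow\Theta$, lying over $Sing\,Z$, such that the pull-back of $E$
modulo torsion is locally free. Let $W\rightarrow\widetilde\Theta$ be the associated
$\PP^1$-bundle of lines. It is a compact K\"ahler fivefold with an action of $\Gamma$. We define $X$
to be any K\"ahler desingularization of
$$(W\times C)/\Gamma.$$
It has dimension $n$.

Let $S\subset W$ be the closure of the section over $\Theta\smallsetminus Z$ defined by
$\OO_\Theta\subset E$. The complement of this section is an affine line bundle
$$P\rightarrow\Theta\smallsetminus Z,$$
whose local sections are the liftings of $1\in\OO_\Theta$ to $E$.

\begin{lemm}\label{geom}
a) The irreducible proper closed analytic subsets of $\Theta$ are points, or translates of the images
of non-zero homomorphisms $T\rightarrow\Theta$.

b) Every meromorphic function on $W$ is constant.

c) In Case I, $X$ is simply connected.
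\end{lemm}
{\bf Proof.} a) An irreducible subvariety of a torus, divided by the identity component of its
stabilizer, is projective (\cite{ueno}, Theorem 10.9). As $T$ is simple and not projective, no
quotient of $\Theta$ contains a non-zero abelian variety. So the subvarieties of $\Theta$ are
translates of subtori, and these are as stated because $T$ is simple.

b) Suppose a prime divisor of $W$ other than $S$ dominates $\Theta$. Outside a proper analytic subset
of $\Theta$, it is an \'etale multisection of $P$, and its barycenter is a section of $E$ lifting $1$.
By a) and Hartogs' theorem, this section extends to $\Theta\smallsetminus Sing\,Z$. This is absurd
since $E$ maps to $\mathcal{I}_Z$. By a) again, the prime divisors which do not dominate $\Theta$ lie
over $Sing\,Z$. So $W$ has only finitely many prime divisors, which proves b).

c) As $E$ is equivariant, $X$ is bimeromorphic to a $\PP^1$-bundle over a desingularization of
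$(\Theta\times C)/\Gamma$. Resolving quotient singularities does not change the fundamental group
(\cite{kollar}, Theorem 7.8). By \cite{armstrong}, $\pi_1(X)$ is therefore the quotient of
$(\pi_1(\Theta)\times\pi_1(C))\rtimes\Gamma$ by the subgroup generated by the elements with a fixed
point on the universal cover of $\Theta\times C$. All the elements $(l,0,\gamma)$ with $\gamma$ a
$3$-cycle, and $(0,l,\gamma)$ with $\gamma$ a transposition, have fixed points. They generate the
whole group. \cqfd

Let $A^*=H^*(B,\C)=H^*(\Theta,\C)^\Gamma$ and $A=A^2$. In Case I, the map
$\alpha\mapsto\sum pr_i^*\alpha$ identifies $\bigwedge^2V_\C$ with $A$, and we put $A_1=A$. In Case
II, $A=A_1\oplus A_2$, where $A_i=pr_i^*\bigwedge^2V_\C$. In both cases we view the $L_{ij}$ and the
$\Pi_i$ as subspaces of $A_1$. Up to a non-zero factor,
\begin{equation}\label{quartic}
\int_\Theta\alpha^4=q(\alpha)^2\ \ \hbox{(Case I)},\qquad
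\int_\Theta(\alpha_1+\alpha_2)^4=q(\alpha_1)q(\alpha_2)\ \ \hbox{(Case II)}.
\end{equation}
(The first formula follows from invariance under $SL(V)$.)

A surface $\Sigma\subset\Theta$ defines a quadratic form $Q_\Sigma(\alpha)=\int_\Sigma\alpha^2$ on
$A$. Suppose $\Sigma$ is irreducible, hence a translate of the image of a homomorphism with
components $a_i\in End\,T$, and let $u_i\in K$ be the action of $a_i$ on $\bigwedge^2V$. Up to a
positive rational factor, $Q_\Sigma$ is then
\begin{equation}\label{qsigma}
q((u_1+u_2+u_3)\alpha)\ \ \hbox{(Case I)},\qquad q(u_1\alpha_1+u_2\alpha_2)\ \ \hbox{(Case II)}.
\end{equation}
It is non-zero because $A$ contains a K\"ahler class. So it has rank $6$, and is an irreducible
polynomial.

To any quadratic form $Q$ on $A$ we attach an endomorphism $\kappa(Q)$ of $\bigwedge^2V_\C$. In Case
I, it is the trace-free part of the self-adjoint endomorphism representing $Q$ with respect to $q$. In
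Case II, it is the map $A_1\rightarrow A_2$ defined in terms of polar forms by
$Q(\alpha_1,\alpha_2)=q(\kappa(Q)\alpha_1,\alpha_2)$. We write $\kappa_\Sigma=\kappa(Q_\Sigma)$. By
(\ref{qsigma}), this is an element of $K$.

\begin{lemm}\label{kappa}
a) If $\Sigma$ is fixed pointwise by a non-trivial element of $\Gamma$, then $\kappa_\Sigma=0$.

b) In Case I, all components of $Z$ define the same quadratic form, and $\kappa_Z\not=0$.

c) In Case II, $\kappa_\Sigma^*\kappa_\Sigma\in\Q$ for every irreducible $\Sigma$, while
$\kappa_Z^*\kappa_Z\notin\Q$.
\end{lemm}
{\bf Proof.} In a), we have $u_1+u_2+u_3=6$ in Case I, and $u_2=0$ in Case II. For b) and c) we use
\begin{equation}\label{resolvent}
(\lambda_1\lambda_2+\lambda_3\lambda_4)-(\lambda_1\lambda_3+\lambda_2\lambda_4)
=(\lambda_1-\lambda_4)(\lambda_2-\lambda_3)\not=0.
\end{equation}
In Case I, up to translation and the action of $\Gamma$, each component of $Z$ is parametrized by
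$z\mapsto(-\phi z,z,\phi z-z)$. Then $u=u_1+u_2+u_3$ acts on $L_{ij}$ by
$(\lambda'_i\lambda'_j+3)/2$, where $\lambda'_i=2\lambda_i-1$. By (\ref{resolvent}) applied to the
$\lambda'_i$, the eigenvalues of $u^*u$ on $\Pi_1$ and $\Pi_2$ differ.

In Case II, $\kappa_\Sigma$ is a rational multiple of $u_2^*u_1$, and $u_i^*u_i$ is the determinant of
$a_i$ on $V$. On the other hand $\kappa_Z=4(1+\wedge^2\phi)$, and by (\ref{resolvent}) the
eigenvalues of $\kappa_Z^*\kappa_Z$ on $\Pi_1$ and $\Pi_2$ differ. \cqfd

In view of Lemma \ref{geom} c), Theorem \ref{main} is a consequence of the following statement, whose
proof occupies the rest of the paper.

\begin{theo}\label{precise} Let $X'$ be a compact complex manifold bimeromorphic to $X$, and let $Y$
be a projective manifold. Then the graded algebras $H^*(X',\R)$ and $H^*(Y,\R)$ are not isomorphic.
In Case II, and in Case I with $n\geq6$, the graded algebras $H^*(X',\C)$ and $H^*(Y,\C)$ are not
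isomorphic either.
\end{theo}

\section{The cohomology algebra of $X'$\label{sec2}}
We put $R^*=H^*(X',\C)$. Automorphisms of $R^*$ will always be graded algebra automorphisms. By
\cite{hironaka}, there is a sequence of blow-ups with smooth centers $\widehat X\rightarrow W\times C$
such that the induced map
$$\pi:\widehat X\rightarrow X'$$
is holomorphic. It has degree $|\Gamma|$, and $\widehat X$ is K\"ahler. The cohomology of $X'$ has a
Hodge decomposition (\cite{DGMS}, 5.22), and $\pi^*$ is an injective morphism of Hodge structures.

\begin{lemm} The meromorphic map $f:X'\dashrightarrow B$ is holomorphic.
\end{lemm}
{\bf Proof.} (Compare \cite{voisin2}, Lemma 1.) Resolve $f$ by blowing up $X'$. The fibers of this
modification are connected and projective. They are sent to points, since $B$ contains no curve by
Lemma \ref{geom} a). \cqfd

We view $A^*$ as a subalgebra of $R^*$ via $f^*$. The general fiber of $f$ has dimension $m=n-4$. For
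$y\in R^{k+2m}$, we denote by $f_*y\in A^k$ the push-forward of $\pi^*y$ to $\Theta$. In Case II,
$R^1=V_\C$ and $A_1=\bigwedge^2R^1$.

Let $M$ be the Hodge group of $H^*(\widehat X,\Q)$. It acts by automorphisms on $R^*$, and it maps
onto $\TT_V$.

\begin{lemm}\label{weights} There is a torus $\TT\subset M$, defined over $\Q$ and mapping
isogenously onto $\TT_V$, with the following properties.

a) If $D\subset R^2$ is the space of $\TT$-invariants, then $R^2=A\oplus D$. Each simple subquotient
of the Hodge structure $H^2(X',\Q)/H^2(B,\Q)$ is trivial or occurs in $H^2(C,\Q)$.

b) In Case I, the weights of $\TT$ on $R^3$ are the $-e_i$, each with multiplicity one, and some of
the weights $0$, $e_i$, $e_i+e_j$, $2e_i$. Every class of weight $2e_i$ in $H^3(\widehat X,\C)$ comes
from $\Theta\times C$.
\end{lemm}
{\bf Proof.} Let $M_1$ be the Hodge group of the sum of the polarizable simple subquotients of
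$H^*(\widehat X,\Q)$. The image of $Ker\,(M\rightarrow M_1)$ in $\TT_V$ is either finite or the whole
of $\TT_V$. It is not finite, because the quotient tori of $M_1$ are compact. So we can choose $\TT$
in this kernel.

Let $k=2$ or $3$. Multiplication by $c_1(\OO_W(1))$, followed by push-forward, is a retraction
$H^k(\widehat X,\Q)\rightarrow H^k(\Theta\times C,\Q)$. It sends $\pi^*H^k(X',\Q)$ into the
$\Gamma$-invariants. By the blow-up and projective bundle formulas, its kernel is a sum of Hodge
structures $H^{k-2}(F,\Q)(-1)$, where each $F$ is a compact K\"ahler manifold with a projective
morphism to $\Theta$.

The simple subquotients of $H^1(F,\Q)$ are polarizable or isomorphic to $V$. Indeed, let
$F\rightarrow T'\rightarrow\Theta$ be the Stein factorization. By Lemma \ref{geom} a) and the purity of
the branch locus, $T'$ is a torus isogenous to a power of $T$, possibly a point. The general fiber of
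$F\rightarrow T'$ generates an abelian subvariety $J$ of $Alb\,F$. The map
$F\rightarrow Alb\,F/J$ factors through $T'$, so $Alb\,F/J$ is a quotient of $T'$.

It remains to list the invariants. We have $H^2(\Theta\times C)^\Gamma=H^2(B)\oplus H^2(C)$. In Case
I, $H^1(\Theta)$ is the tensor product of $V$ with the standard representation of $\mathfrak{S}_3$,
which gives
$$H^3(\Theta\times C)^\Gamma=H^3(B)\oplus(Sym^2V\otimes H^1(C)),\qquad H^3(B)\cong{\textstyle\bigwedge^3}V.$$
The lemma follows. \cqfd

Note that $D$ contains all the Hodge classes of degree $2$. The aim of this section is the following
Proposition.

\begin{prop}\label{key} Let $g$ be an automorphism of $R^*$ such that $g(A)=A$ and $g(D)=D$. Then $g$
preserves $A_1$ and each of the planes $\Pi_i$.

In Case II, $g$ also preserves $A_2$, and any connected algebraic group of such automorphisms
preserves a line in $Hom\,(A_1,A_2)$ generated by an isomorphism.
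\end{prop}

Call a prime divisor of $X'$ {\it vertical} if it does not dominate $B$. Its image is then a point or
a surface, so there are finitely many of them. Let $\mathcal{S}$ be the finite set of irreducible
surfaces of $\Theta$ lying over the images of the vertical divisors. For $d\in D$, we consider the
quadratic form
$$Q_d(\alpha)=\int_{X'}d^{n-2}\alpha^2,\quad\alpha\in A.$$
We will use two Lemmas, whose proofs are postponed.

\begin{lemm}\label{permute} An automorphism $g$ as in Proposition \ref{key} permutes the lines
$\C Q_\Sigma$, $\Sigma\in\mathcal{S}$.
\end{lemm}

\begin{lemm}\label{span} Let $\mathcal{V}$ be the complex vector space generated by the
$\kappa_\Sigma$, $\Sigma\in\mathcal{S}$, and the $\kappa(Q_d)$, $d\in D$. Then $\mathcal{V}$ is the
space generated by the $\kappa_\Sigma$, $\Sigma\in\mathcal{S}$, and $\kappa_Z$.
\end{lemm}

{\bf Proof of Proposition \ref{key}.} In Case I, $g$ is a similitude of $A$ by (\ref{quartic}). Its
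action on quadratic forms becomes, after applying $\kappa$, conjugation by $g$ up to a factor. This
action preserves $\mathcal{V}$ and permutes the spaces $\C\kappa_\Sigma$, $\Sigma\in\mathcal{S}$. If
one of these $\kappa_\Sigma$ is non-zero, we take $t=\kappa_\Sigma$. Otherwise
$\mathcal{V}=\C\kappa_Z$, and we take $t=\kappa_Z$. Being non-zero and of trace $0$, $t$ is not in
$\Q$, and Lemma \ref{planes} applies.

In Case II, $g$ preserves $A_1=\bigwedge^2R^1$. By (\ref{quartic}), it also preserves $A_2$, and it
induces similitudes $g_1,g_2$ of $A_1,A_2$. The action on $\kappa$ is now
$\kappa\mapsto g_2\kappa g_1^{-1}$ up to a factor. Let $r$ be the number of distinct lines generated
by the non-zero $\kappa_\Sigma$, $\Sigma\in\mathcal{S}$. We apply Lemma \ref{planes} to $g_1$ and to
the following element $t$.

- If $r=0$, then $\mathcal{V}=\C\kappa_Z$, and we take $t=\kappa_Z^*\kappa_Z$. It is irrational by
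Lemma \ref{kappa} c).

- If $r=1$, with line $\C\kappa_\Sigma$, we take for $t$ the trace-free part of
$\kappa_\Sigma^{-1}\kappa_Z$. It is non-zero by Lemma \ref{kappa} c). Conjugation by $g_1$ preserves
$\kappa_\Sigma^{-1}\mathcal{V}=\C\oplus\C t$, hence also $\C t$.

- If $r\geq2$, we take $t=\kappa_\Sigma^{-1}\kappa_{\Sigma'}$, where $\kappa_\Sigma$ and
$\kappa_{\Sigma'}$ generate two of the lines.

Finally, a connected group preserves each of the $r$ lines, and preserves $\C\kappa_Z$ if $r=0$. These
lines are generated by non-zero elements of $K$, which are invertible. \cqfd

To prove Lemmas \ref{permute} and \ref{span}, we have to describe $X'$ away from the images of its
vertical divisors. The next Lemma does this without any K\"ahler assumption.

\begin{lemm}\label{hartogs} Let $\mathcal{X}\rightarrow\Omega$ be a proper surjective holomorphic map
of connected complex manifolds. Let $\psi:\mathcal{X}\dashrightarrow\Omega\times\Phi_0$ be a
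bimeromorphic map over $\Omega$, where $\Phi_0$ is a compact manifold. Assume that $\psi$ is a local
isomorphism outside an analytic subset of codimension $\geq2$ of $\mathcal{X}$. Then
$\mathcal{X}\cong\Omega\times\Phi$ over $\Omega$, for a compact manifold $\Phi$, in such a way that
$\psi$ is the product of $Id_\Omega$ and a bimeromorphic map $\Phi\dashrightarrow\Phi_0$.
\end{lemm}
{\bf Proof.} Lift local coordinate vector fields of $\Omega$ horizontally to $\Omega\times\Phi_0$, and
pull them back by $\psi$. By Hartogs' theorem, we get commuting holomorphic vector fields on
$\mathcal{X}$ lifting the coordinate fields. Their flows trivialize $\mathcal{X}$ locally over
$\Omega$, compatibly with $\psi$. The resulting isomorphisms between fibers are determined by this
compatibility, so the local trivializations glue. \cqfd

Let $U_1\subset\Theta$ be the complement of $Sing\,Z$, of the points with non-trivial stabilizer, and
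of the points lying over the images of the vertical divisors. Let $U=U_1\smallsetminus Z$. We put
$X'_{U_1}=X'\times_BU_1$, and define $X'_U$ likewise. These are \'etale covers of open sets of $X'$.
In $X'_{U_1}$, the inverse image of a proper analytic subset of $\Theta$ has codimension $\geq2$.

The meromorphic map $X'_{U_1}\dashrightarrow C$ is holomorphic, since $C$ is a torus. For
$\xi\in H^*(\Theta\times C,\C)^\Gamma$, we put
$$\xi'=|\Gamma|^{-1}\pi_*\xi\in R^*.$$
As $\pi$ induces a proper modification $\widehat X_{U_1}\rightarrow X'_{U_1}$, the classes $\xi$ and
$\xi'$ have the same pull-back to $X'_{U_1}$. We fix an ample class $\beta$ on $C$, so that
$\beta'\in D$. The divisor $S\times C$ dominates $\Theta\times C$, hence its strict transform in $X'$
is a divisor. Let $s\in D$ be its class.

\begin{lemm}\label{trivial}
a) There is a compact manifold $\Phi$, bimeromorphic to $\PP^1\times C$, such that the pull-back of
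$X'_U$ to $P_{\mid U}$ is the product $P_{\mid U}\times\Phi$. In particular
$H^*(X'_U)=H^*(U)\otimes H^*(\Phi)$.

b) Each $d\in D$ pulls back on $X'_U$ to a class of the form $1\otimes d_\Phi$.

c) In $H^4(U_1,\C)$, we have $f_*(s^3\beta'^{\,n-5})=-(\int_C\beta^{n-5})[Z]$.
\end{lemm}
{\bf Proof.} a) The pull-back of $E$ to $P$ has a canonical $\Gamma$-invariant basis, which is
meromorphic on $W$. So the pull-back of $W\times C$ to $P$ is $P\times\PP^1\times C$. We claim that,
over a dense Zariski open set of $\Theta$, the pull-back of $\widehat X$ to $P$ is a product
$P\times\Phi_0$, where $\Phi_0$ is a blow-up of $\PP^1\times C$.

We argue by induction on the number of blow-ups. A center which does not dominate $\Theta$ disappears
when we shrink the open set. A center which dominates $\Theta$ gives a family of subvarieties of the
projective fiber obtained at the previous step, hence a meromorphic map from $W$ to a Chow variety.
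This map is constant by Lemma \ref{geom} b). So the center is generically a product, and so is the
blow-up. This proves the claim.

The bimeromorphic map $X'_U\times_UP_{\mid U}\dashrightarrow P_{\mid U}\times\Phi_0$ is the inverse of
a proper modification over our Zariski open set, and what lies over the complement has codimension
$\geq2$. So Lemma \ref{hartogs} applies. The statement on cohomology follows, as $P$ has contractible
fibers. The trivialization is compatible with the bimeromorphic map to $P\times\PP^1\times C$. Hence
$\Gamma$ acts diagonally, and the map to $C$ and the transform of $S\times C$ both come from $\Phi$.

b) We have $H^k(U)=H^k(\Theta)$ for $k\leq2$ and $H^1(\Phi)=H^1(C)$. So $H^1(U)\otimes H^1(\Phi)$ has
no non-zero $\Gamma$-invariant, and $d$ pulls back to $a(d)\otimes1+1\otimes d_\Phi$, where $a(d)$ is
linear in $d$. The class
$$f_*(d^{m+1})=(m+1)\Big(\int_\Phi d_\Phi^m\Big)a(d)$$
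is a $\TT$-invariant element of $A$, hence is $0$. The polynomial $\int_\Phi d_\Phi^m$ is not
identically zero on $D$, since $\int_\Phi s_\Phi\beta^{m-1}=\int_C\beta^{m-1}>0$. Thus $a=0$.

c) Let $X'_c$ be the fiber of $X'_{U_1}\rightarrow C$ over a sufficiently general point. It is smooth
and proper over $U_1$, and its part lying over $Z$ has codimension $\geq2$. By a), the bimeromorphic
map $X'_c\dashrightarrow W_{U_1}$ is an isomorphism over $U$, because the general fiber of
$\Phi\rightarrow C$ is a smooth curve. Applying Lemma \ref{hartogs} over small balls of $U_1$, with
$\Phi_0=\PP^1$, we conclude that $X'_c\cong W_{U_1}$. The class $s$ restricts to the class of $S$,
which is $h=c_1(\OO_W(1))$ over $U_1$. The push-forward of $h^3$ is $c_1(E)^2-c_2(E)=-[Z]$, and
$\beta'^{\,n-5}$ pulls back to $(\int_C\beta^{n-5})[X'_c]$. \cqfd

{\bf Proof of Lemma \ref{permute}.} The space
$$D_v=\{d\in D,\ d\cdot A^8=0\}$$
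is preserved by $g$, since $A^8$ is generated by fourth powers of elements of $A$. We first show that
it is generated by the classes of the vertical divisors. These clearly belong to $D_v$. Conversely,
let $d\in D_v$, and let $\omega$ be a K\"ahler class on $\widehat X$. Each Hodge component $d_0$ of
$d$ annihilates $A^8$. On the general fiber of $\widehat X\rightarrow\Theta$ we thus have
$\int d_0\,\omega^{m-1}=0$ and, if $m\geq2$, $\int d_0\overline{d_0}\,\omega^{m-2}=0$. By the
Hodge--Riemann relations, $d_0$ vanishes on this fiber. So $d_\Phi=0$, and $d$ vanishes on
$f^{-1}(U/\Gamma)$ by Lemma \ref{trivial} b). It is therefore a combination of vertical divisors.

For $y\in R^{2m}$ and $\alpha\in A$, consider the symmetric bilinear form
$$b_{y,\alpha}(d,d')=\int_{X'}dd'y\,\alpha^2$$
on $D_v$. The divisors lying over points of $B$ are in the kernel of all these forms. Let
$F_1,\ldots,F_r$ be the other vertical divisors, and let $\Sigma_i\in\mathcal{S}$ lie over $f(F_i)$.
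The class $f_*(F_iF_jy)$ is supported over $f(F_i)\cap f(F_j)$. Hence $b_{y,\alpha}(F_i,F_j)$ is $0$
if $f(F_i)\not=f(F_j)$, and is of the form $c_{ij}(y)Q_{\Sigma_i}(\alpha)$ otherwise. It follows that
\begin{equation}\label{det}
\det\big(b_{y,\alpha}(F_i,F_j)\big)=c(y)\prod_iQ_{\Sigma_i}(\alpha)
\end{equation}
for some polynomial $c$.

We check that $c\not=0$, by the usual negativity argument. Take for $\alpha$ a K\"ahler class of
$\Theta$ belonging to $A$, and $y=\pi_*\omega^m$. The form
$\langle x,x'\rangle=\int_{\widehat X}xx'\omega^m\alpha^2$ on $H^{1,1}_\R(\widehat X)$ has only one
positive sign. This follows by passing to the limit in the Hodge index theorem for products of
K\"ahler classes \cite{DN}. As $\langle\alpha,\alpha\rangle>0$, the form is negative semi-definite on
$\alpha^\perp$, which contains all divisors not dominating $\Theta$. Suppose that
$x=\pi^*\sum a_iF_i$, $a_i\in\R$, is isotropic. Write $x=x_+-x_-$, with $x_\pm$ effective and without
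common component. Since $\langle x_+,x_-\rangle\geq0$, both $x_+$ and $x_-$ are isotropic, hence lie
in the kernel of the form. Thus $\langle x_\pm,\omega\rangle=0$, so that no component of $x_\pm$ maps
onto a surface of $\Theta$. This means that all the $a_i$ vanish.

So the $F_i$ form a basis of the quotient of $D_v$ by the common kernel of the $b_{y,\alpha}$. The
non-zero polynomial (\ref{det}) is then preserved by $g$ up to a scalar, and $g$ permutes its
irreducible factors $Q_{\Sigma_i}$ up to scalars. \cqfd

{\bf Proof of Lemma \ref{span}.} The kernel of the restriction from $H^4(\Theta,\C)$ to a dense Zariski
open set is generated by the classes of the surfaces contained in the complement. For $U_1$, these are
the elements of $\mathcal{S}$ and surfaces with $\kappa_\Sigma=0$ (Lemma \ref{kappa} a)). The product
$s^3\beta'^{\,n-5}$ is a linear combination of powers $d^{n-2}$, $d\in D$. So Lemma \ref{trivial} c)
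shows that $\kappa_Z\in\mathcal{V}$.

Conversely, let $d\in D$. By Lemma \ref{trivial} b), $f_*(d^{n-2})$ vanishes on $U$. In Case I, Lemma
\ref{kappa} b) then shows that $\kappa(Q_d)$ is a combination of $\kappa_Z$ and the $\kappa_\Sigma$,
$\Sigma\in\mathcal{S}$. In Case II, the general fiber of $f$ is a curve, so $D=\C s\oplus D_v$. As
$D_v$ is generated by vertical divisors, $f_*(d^3)$ is a multiple of $f_*(s^3)$ on $U_1$, and we
conclude by Lemma \ref{trivial} c). \cqfd

\section{The automorphisms of the cohomology algebra\label{sec3}}
Let $G$ be the automorphism group of the graded algebra $H^*(X',\Q)$. It is a linear algebraic group
over $\Q$, with identity component $G^0$. Choose a maximal torus $\Sb_M$ of $M$ containing $\TT$, and
a maximal torus $\Sb$ of $G$ containing the image of $\Sb_M$, both defined over $\Q$. Let $N$ be the
normalizer of $\Sb$ in $G(\C)$. We say that a cocharacter $\nu$ of $G_\C$ is {\it odd} if $\nu(-1)$
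acts by $(-1)^k$ on $R^k$. This notion is invariant under conjugation.

\begin{prop}\label{normalizer}
a) The torus $\Sb$ preserves each line $L_{ij}$. The group $N$ permutes these lines and preserves each
plane $\Pi_i$.

b) An odd cocharacter of $\Sb$ acts non-trivially on $A_1$.

c) Suppose that $g\in N$ exchanges $L_{13}$ and $L_{24}$ and preserves the other four lines. Then we
are in Case I, $n=5$, and $g\notin G^0(\C)$.
\end{prop}

Since $\Sb$ commutes with $\TT$, it preserves $A$ and $D$, and these two spaces have no character of
$\Sb$ in common. So an element of $N$ which preserves $A$ also preserves $D$, and Proposition
\ref{key} applies to it. We put
$$\eta_1=e_1+e_2,\quad\eta_2=e_1+e_3,\quad\eta_3=e_1+e_4.$$
The weights of $\TT$ on $R^2$ are $0$ and the $\pm\eta_i$. The lattice $\Lambda$ consists of the
$\sum c_i\eta_i$ where the $c_i$ are all in $\mathbb{Z}$ or all in $\frac12+\mathbb{Z}$. Below,
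``weight'' without qualification refers to $\TT$, and $\chi_{ij}$ denotes the character of $\Sb$ on
$L_{ij}$.

\vspace{0.3cm}

{\bf Proof in Case II.} The lines $\C\epsilon_i\subset R^1$ have distinct weights. So they are
preserved by $\Sb$ and permuted by $N$, and $N$ acts on the six lines $L_{ij}$ through
$\mathfrak{S}_4$. This action is by even permutations, which proves c). An odd cocharacter acts on the
$\epsilon_i$ with odd exponents $m_i$, and the sums $m_i+m_j$, $i\not=j$, cannot all vanish. This
proves b).

By the last assertion of Proposition \ref{key}, the characters of $\Sb$ on $A_2$ are the
$\chi_{ij}+\chi$, for a single character $\chi$. For $g\in N$, the weights on $g(A_2)$ are therefore
the $\pm\eta_i+w$, for a single $w$. They must be weights of $R^2$, which forces $w=0$. Thus
$g(A)=A$, and a) follows from Proposition \ref{key}. \cqfd

{\bf Proof in Case I.} The space $H^1(\Theta,\C)$ has the basis
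$$x_i=\sum_{k=1}^3\theta^k\,pr_k^*\epsilon_i,\qquad y_i=\sum_{k=1}^3\theta^{-k}\,pr_k^*\epsilon_i,$$
where $\theta$ is a primitive cube root of $1$. The line $L_{ij}$ is generated by
$\alpha_{ij}=x_iy_j+y_ix_j$. For $\{i,j,k,l\}=\{1,2,3,4\}$, the class
$v_i=x_jx_kx_l+y_jy_ky_l\in A^3$ has weight $-e_i$. By Lemma \ref{weights}, the $\alpha_{ij}$ and the
$v_i$ generate weight spaces of dimension $1$, hence are eigenvectors of $\Sb$. We have
$\alpha_{ij}^2=\pm2x_iy_ix_jy_j$ and $v_iv_j=\pm\alpha_{ij}x_ky_kx_ly_l$. It follows that
\begin{equation}\label{rel}
\C\,\alpha_{ij}^2\alpha_{kl}^2=\C\,v_iv_j\alpha_{ij}=A^8.
\end{equation}
If a cocharacter of $\Sb$ acts trivially on $A$, its exponents $m_i$ on the $v_i$ satisfy $m_i+m_j=0$
for $i\not=j$, by (\ref{rel}). So they vanish, and the cocharacter is not odd. This proves b). We
prove a) and c) in four steps.

\vspace{0.2cm}

{\it Step 1. For $g\in N$, either $g(A)=A$ or $g(A)\subset D$.}

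The classes $g(\alpha_{ij})$ and $g(v_i)$ are eigenvectors of $\Sb$. Let $a_{ij}$ and $b_i$ be their
weights, which lie in $\Lambda$. The non-zero $a_{ij}$ are distinct elements of
$\{\pm\eta_1,\pm\eta_2,\pm\eta_3\}$. By (\ref{rel}),
$$a_{12}+a_{34}=a_{13}+a_{24}=a_{14}+a_{23}.$$
A non-zero element of $\Lambda$ is the sum of two weights of $R^2$ in at most one way, so these sums
are $0$. Then (\ref{rel}) gives $b_i+b_j+a_{ij}=0$, whence
\begin{equation}\label{b1}
-2b_1=a_{12}+a_{13}+a_{14}.
\end{equation}
The non-zero terms on the right involve distinct $\eta_i$. By the description of $\Lambda$, the three
terms are all zero or all non-zero. This proves Step 1.

\vspace{0.2cm}

{\it Step 2. The group $N\cap G^0(\C)$ fixes each $\chi_{ij}$.}

This group acts on the characters of $\Sb$ through the Weyl group of the reductive quotient of $G^0$.
Choose a Levi subgroup of $G^0_\C$ containing $\Sb$. Each root $\rho$ gives a homomorphism
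$SL_2\rightarrow G_\C$, and in its image an element $w_\rho\in N$ with
$$w_\rho\chi=\chi-\langle\chi,\rho^\vee\rangle\rho,\qquad w_\rho^2=\rho^\vee(-1).$$
We cannot have $w_\rho(A)\subset D$, for all the $\eta_i$ would then be multiples of
$\rho_{\mid\TT}$. By Step 1 and Proposition \ref{key}, $w_\rho$ preserves each $\Pi_i$. So if $w_\rho$
moves some $\chi_{ij}$, then $\rho$ is proportional to one of the independent characters
$$\chi_{12}-\chi_{34},\quad\chi_{13}-\chi_{24},\quad\chi_{14}-\chi_{23},$$
and $w_\rho$ exchanges the corresponding two $\chi_{ij}$ and fixes the other four.

Assume there is such a root. The root system is stable under $Aut\,\C$. By (*), we get Galois
conjugate roots $\rho$, $\rho'$, proportional to $\chi_{12}-\chi_{34}$ and $\chi_{13}-\chi_{24}$
respectively, with
$$\langle\chi_{12},\rho^\vee\rangle=\langle\chi_{13},\rho'^\vee\rangle=:k.$$
The reflection in any root of the plane generated by $\rho,\rho'$ moves some $\chi_{ij}$. So the only
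roots in this plane are $\pm\rho,\pm\rho'$, and the two copies of $SL_2$ commute. Both fix
$\alpha_{14}$ and $\alpha_{23}$, because adding a non-zero multiple of $\eta_1$ or $\eta_2$ to
$\pm\eta_3$ never gives a weight of $R^2$. Hence they act trivially on $A^8$. By (\ref{rel}),
$\rho^\vee$ and $\rho'^\vee$ then act on $v_1$ with the same exponent, namely $-k/2$.

The element $w=w_\rho w_{\rho'}$ thus satisfies $w^2(v_1)=v_1$. By (\ref{b1}), $w(v_1)$ has weight
$(\eta_1+\eta_2-\eta_3)/2=-e_4$, so it is a multiple of $v_4$. By (\ref{rel}), the class
$v_1\,w(v_1)\,\alpha_{14}$ is a non-zero element of $A^8$, hence is fixed by $w$. But $w$ sends it to
$w(v_1)\,v_1\,\alpha_{14}$, which is its opposite since $v_1$ has odd degree. This contradiction
proves Step 2.

\vspace{0.2cm}

{\it Step 3. Every $g\in N$ preserves $A$.}

Otherwise $g(A)\subset D$. The subgroup $N\cap G^0(\C)$ is normal in $N$, so by Step 2 the characters
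$g\chi_{ij}$ are invariant under the Weyl group. A positive multiple of each of them thus extends to
a character of $G^0_\C$. In particular, they are trivial on the identity component $\Sb'_M$ of
$\Sb_M\cap[M,M]$.

By Lemma \ref{weights} a), $\Sb_M$ acts trivially on $D$ if $n=5$. If $n\geq6$, it acts on $D$ through
its image in the Hodge group of $C_1$. This group is $SL_2$, so $\Sb_M$ and $\Sb'_M$ have the same
image in it. In all cases, $\Sb_M$ acts trivially on $g(A)$. Now the cocharacter defining the Hodge
structure of $\widehat X$ is conjugate in $M(\C)$ to a cocharacter $\nu$ of $\Sb_M$. Then
$g^{-1}\nu g$ is an odd cocharacter of $\Sb$ acting trivially on $A$, which contradicts b).

Together with Proposition \ref{key}, Step 3 proves a).

\vspace{0.2cm}

{\it Step 4. Proof of c).}

Let $g$ be as in c). By Step 2, $g\notin G^0(\C)$. Assume that $n\geq6$. For $\zeta\in H^1(C,\C)$, the
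class $x_iy_i\zeta$ is $\Gamma$-invariant. By Lemmas \ref{weights} b) and \ref{trivial} a), the map
$\zeta\mapsto(x_iy_i\zeta)'$ is an isomorphism from $H^1(C,\C)$ to the subspace of weight $2e_i$ of
$R^3$. Choose an eigenvector $u=(x_1y_1\zeta_1)'$ of $\Sb$, and a class $\zeta_2$ such that
$\int_C\zeta_1\zeta_2\beta^{n-6}\not=0$.

Let $\{j,k,l\}=\{2,3,4\}$ and $u_j=(x_jy_j\zeta_2)'$. By Lemma \ref{trivial}, the class
$f_*(uu_js\beta'^{\,n-6})$ coincides on $U$ with a non-zero multiple of $x_1y_1x_jy_j$. By
(\ref{qsigma}), $Q_\Sigma(\alpha_{kl})=0$ for every surface $\Sigma$. Hence
$$\int_{X'}u\,u_j\,s\,\beta'^{\,n-6}\,\alpha_{kl}^2\not=0.$$
We apply $g$, which preserves $D$. The eigenvector $g(u)$ has a weight $b$. With the notation of Step
1, we find for each $j$ a weight $b'$ of $R^3$ such that $b+b'=-2a_{kl}=2a_{1j}$.

Write $a_{1j}=e_p+e_{p'}$. The linear form on $\Lambda$ equal to $1$ on $e_p,e_{p'}$ and to $-1$ on the
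other two $e_i$ takes the value $4$ on $b+b'$, and is at most $2$ on the weights of $R^3$. So it takes
the value $2$ on $b$, which gives
$$b\in\{2e_p,\ 2e_{p'},\ e_p+e_{p'}\}.$$
For our $g$, the pair $\{p,p'\}$ is successively $\{1,2\}$, $\{2,4\}$ and $\{1,4\}$. The three
corresponding sets have no common element. This contradiction shows that $n=5$. \cqfd

\section{Proof of Theorem \ref{precise}}
Let $Y$ be a projective manifold, and assume there is an isomorphism of graded algebras
$$\gamma:H^*(Y,\C)\cong R^*.$$
It gives $R^*$ a second rational structure. So each $\sigma\in Aut\,\C$ acts semilinearly on $R^*$ in
two ways, which we denote by $\sigma_X$ and $\sigma_Y$. We write $\iota$ for complex conjugation.

The Hodge group of $H^*(Y,\Q)$ acts by algebra automorphisms. As $Y$ is projective, this group has a
compact maximal torus $\Sb_Y$ defined over $\Q$. The cocharacter defining the Hodge structure of $Y$
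is conjugate to a cocharacter $\nu$ of $\Sb_Y$, which is odd. We embed $\Sb_Y$ in a maximal torus,
defined over $\Q$, of the automorphism group of $H^*(Y,\Q)$. The maximal tori of $G_\C$ are conjugate
under $G^0(\C)$. After replacing $\gamma$ with $k\circ\gamma$ for some $k\in G^0(\C)$, we may thus
assume that this maximal torus is identified with $\Sb$. Then $\sigma_X$ and $\sigma_Y$ both normalize
$\Sb(\C)$, so that
$$g_\sigma:=\sigma_Y\sigma_X^{-1}\in N.$$
By Proposition \ref{normalizer} a), $\sigma_Y$ permutes the lines $L_{ij}$, and it permutes the three
planes $\Pi_i$ in the same way as $\sigma_X$. In particular the $\sigma_Y$ act transitively on the
planes, and $\iota_Y$ preserves each of them.

We claim that $\iota_Y$ exchanges the two lines of each plane. Otherwise it preserves both lines of
some $\Pi_i$. Since it acts by $-1$ on the characters of $\Sb_Y$, this torus acts trivially on
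$\Pi_i$. The space of invariants of $\Sb_Y$ is stable under all the $\sigma_Y$, so it contains the
three planes. Then $\nu$ acts trivially on $A_1$, which contradicts Proposition \ref{normalizer} b).

On the other hand, $\iota_X$ acts through the permutation $(13)(24)$. It exchanges the two lines of
$\Pi_1$ and the two lines of $\Pi_3$, and it preserves $L_{13}$ and $L_{24}$. Hence $g_\iota$
exchanges $L_{13}$ and $L_{24}$ and preserves the other four lines. By Proposition \ref{normalizer}
c), we are in Case I with $n=5$, and $g_\iota\notin G^0(\C)$. This proves the statement with complex
coefficients.

Finally, suppose that the isomorphism we started with was defined over $\R$. Then
$\iota_Y=k\,\iota_Xk^{-1}$, so that
$$g_\iota=k\,(\iota_Xk^{-1}\iota_X^{-1})\in G^0(\C).$$
This is a contradiction, which proves the statement with real coefficients. \cqfd

The only property of $Y$ used above is that each $H^k(Y,\Q)$ carries a polarizable Hodge structure of
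weight $k$, compatible with the cup-product. Theorems \ref{main} and \ref{precise} therefore remain
true if one allows $Y$ to be a Moishezon manifold, or a projective variety with quotient
singularities.

\end{document}
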